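# Extending Convexity and Martingale Inequalities from Vectors to Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A symmetric norm on vectors, applied to singular values, gives a unitarily invariant norm on matrices. For the Schatten norms, the basic convexity and martingale inequalities are as good as those of $\ell_p$. For general norms, quantitative results have required extra lattice hypotheses or a change of norm.

We settle two such extension problems for all symmetric norms. The modulus of convexity passes to matrices with a loss of at most one logarithm, and no smaller power of the logarithm suffices. Power type $q$ always extends when $q>2$, and can fail to extend when $q=2$. The UMD property passes from a symmetric space to all its noncommutative versions, which answers a question recorded by Pisier and Xu. The matrix UMD constant is at most a universal multiple of the fourth power of the vector constant.

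## I. Introduction

Uniform convexity and the unconditionality of martingale differences (UMD) govern much of the analysis that can be done in a normed space. The first controls, for example, the rates of regularized learning methods for matrices [8]. The second is equivalent to boundedness of the vector-valued Hilbert transform [19]. Both are much easier to check for a symmetric norm on vectors than for the associated matrix norm.

The moduli of convexity of the Schatten classes were estimated in [2], and sharp constants were found in [3]. Arazy [4] studied which geometric properties pass from a general symmetric norm to matrices. Uniform convexity does so qualitatively [5]. The power-type estimates of [6], [7] need an equivalent renorming, or lattice convexity and concavity with constant one.

The noncommutative $L_p$ spaces with $1<p<\infty$ are UMD [9], [10], with constants of the classical order [11]. Whether UMD passes from a symmetric space $E$ to the operator space $E(\mathcal M)$ is listed as a long-standing open problem in [12, Section 7]. Martingale inequalities are known when the symmetric norm is applied jointly in the probability and operator variables [11], [13]. UMD instead concerns the mixed norm $L_2(\Omega;E(\mathcal M))$, which is not determined by the joint distribution.

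We approach both questions by the method that Oymak, Mohan, Fazel and Hassibi [1] used for low-rank recovery. They restrict to matrices with fixed singular vectors, apply a vector theorem there, and return to all matrices by a singular value inequality. Here the same plan needs two further steps. For convexity, we compare a rotation of the singular vectors with a family of signed permutations of the singular values. For UMD, we replace each singular value by a norm that has a controlled UMD constant.

To our knowledge, the resulting bounds and the counterexample are new. The qualitative UMD statement also follows quickly from Lemma 4 below and the lattice theory of Rubio de Francia [14], so it may have been observed independently. The fourth-power bound uses Lemma 5 as well.

## II. Basic Definitions and Notation

Scalars are real or complex, and $\langle\cdot,\cdot\rangle$ is the real part of the usual inner product. Unless stated otherwise, $c,C,C_0,\dots$ are positive universal constants.

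Let $J$ be $\{1,\dots,n\}$ with $n\ge2$, or $\mathbb N$, or an interval $(0,\alpha)$ with $\alpha\le\infty$. Write $\bar u$ for the decreasing rearrangement of $|u|$. A Banach function space $(E,\|\cdot\|_v)$ on $J$ is *symmetric* if $\bar u\le\bar w$ and $w\in E$ imply $u\in E$ and $\|u\|_v\le\|w\|_v$.

For discrete $J$, let $\mathcal M=B(\ell_2(J))$ with the usual trace. For $J=(0,\alpha)$, let $\mathcal M$ be any von Neumann algebra with a faithful normal semifinite trace of total mass at most $\alpha$. Let $\sigma_t(X)$, $t>0$, be the left-continuous singular value function, so that $\sigma_t=\sigma_{\lceil t\rceil}$ for matrices. Put $\Sigma(X)=(\sigma_t(X))_{t\in J}$. The space $E(\mathcal M)$ consists of the measurable operators with $\Sigma(X)\in E$, normed by
$$\|X\|_m=\|\Sigma(X)\|_v .$$
As in [1], $S(U,V)$ is the space of matrices $U\operatorname{diag}(a)V^*$ for fixed unitaries $U,V$.

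**Definition: Modulus of convexity.** For $0<\epsilon\le2$,
$$\delta(\epsilon)=\inf\{1-\|\tfrac{u+w}2\|:\ \|u\|,\|w\|\le1,\ \|u-w\|\ge\epsilon\},$$
and $\delta(0)=0$. We write $\delta_v$ and $\delta_m$ for the moduli of $E$ and $E(\mathcal M)$. A modulus has *power type $q$* if $\delta(\epsilon)\ge\kappa\epsilon^q$ for some $\kappa>0$.

Figiel [18] proved that every normed space of dimension at least two satisfies
$$\delta(s)/s^2\le C\,\delta(s')/s'^2\qquad(0<s\le s'\le2).\tag{1}$$

Let $\Omega=\{\pm1\}^N$ carry the uniform measure, and let $\mathbb E_j$ be conditional expectation given the first $j$ coordinates. Put $d_0=\mathbb E$ and $d_j=\mathbb E_j-\mathbb E_{j-1}$. For signs $\varepsilon_j$, put $T_\varepsilon=\sum_{j=0}^N\varepsilon_jd_j$.

**Definition: UMD constant.** For a Banach space $\mathcal Y$, let $\beta(\mathcal Y)$ be the supremum over $N$ and $\varepsilon$ of the norm of $T_\varepsilon$ on $L_2(\Omega;\mathcal Y)$. The space is UMD if $\beta(\mathcal Y)<\infty$.

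This agrees with the definition by general martingales. The constant does not increase on passing to subspaces, quotients or duals, and UMD spaces are reflexive [19, Chapter 4]. By [11] and the change of exponent in [19, Theorem 4.2.3],
$$\beta(L_p(\mathcal M))\le C\max\{p,p'\}\qquad(1<p<\infty,\ 1/p+1/p'=1).\tag{2}$$

For a real function $h$ on $\Omega$, define
$$\mathsf Sh=\Big(\sum_j|d_jh|^2\Big)^{1/2},\qquad \mathsf Gh=|h|+\mathsf Sh .$$
If $h$ takes values in a Banach function space $F$, we apply these definitions at each point of $J$. Khintchine's inequality gives $\mathsf Sh\le\sqrt2\,\mathbb E_\varepsilon|T_\varepsilon h|$ pointwise. Hence
$$\|\mathsf Sh\|_{L_2(F)}\le\sqrt2\,\beta(F)\|h\|_{L_2(F)},\qquad\|\mathsf Gh\|_{L_2(F)}\le3\beta(F)\|h\|_{L_2(F)}.\tag{3}$$

## III. Key Observations

We start from Mirsky's inequality. Its case $p=1$ is the key lemma of [1].

**Lemma 1 ([15], [16]) (Key Lemma).** *For $1\le p<\infty$,*
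$$\|\Sigma(X)-\Sigma(Y)\|_p\le\|X-Y\|_p .$$

The difference of singular values gives no upper bound on the distance between matrices, because it does not see a rotation of the singular vectors. The next lemma gives such a bound using signed permutations. The dyadic splitting in its proof is a standard device of perturbation theory; see, e.g., [23].

**Lemma 2 (Rotations and permutations).** *Let $J=\{1,\dots,n\}$. Let $G=U\operatorname{diag}(a)V^*$ and $Y=U\operatorname{diag}(x)V^*$, with $a,x$ nonnegative and nonincreasing. Let $D$ be a Hermitian unitary, and put $H=G-DGD$. There are signed permutations $\pi_t$, piecewise constant in $t\in(0,1)$, such that*
$$\|H\|_m\le C_1\int_0^1\|a-\pi_ta\|_v\,dt,\qquad\int_0^1t\,\langle x,a-\pi_ta\rangle\,dt\le\langle Y,H\rangle.\tag{4}$$

*Proof.* We identify vectors with diagonal matrices.

*Step 1: reduction to one sign.* Put $W_1=U^*DU$ and $W_2=V^*DV$. The matrices $P=(W_1+W_2)/2$ and $Q=(W_1-W_2)/2$ are Hermitian contractions, and
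$$W_1U^*HV=(Pa-aP)+(Qa+aQ).$$
The first summand is skew-Hermitian and the second is Hermitian. The same formula holds for $Y-DYD$, with $x$ in place of $a$. Since $2\langle Y,H\rangle=\langle Y-DYD,H\rangle$,
$$2\langle Y,H\rangle=\sum_{i,j}|P_{ij}|^2(x_i-x_j)(a_i-a_j)+\sum_{i,j}|Q_{ij}|^2(x_i+x_j)(a_i+a_j).$$
Every term is nonnegative. Choose $(R,\eta)=(P,1)$ or $(Q,-1)$, according to which summand has the larger norm, and put
$$\Delta_{ij}=a_i-\eta a_j,\qquad\gamma_{ij}=(x_i-\eta x_j)\Delta_{ij}\ge0,\qquad K=(\Delta_{ij}R_{ij})_{i,j}.$$
Then
$$\|H\|_m\le2\|K\|_m,\qquad\sum_{i,j}\gamma_{ij}|R_{ij}|^2\le2\langle Y,H\rangle.\tag{5}$$
Call a set $\{i,j\}$ a *pair*, allowing $i=j$. Its *length* is $|\Delta_{ij}|$ and its *cost* is $\gamma_{ij}$.

*Step 2: splitting by length.* Fix a smooth even function $\phi\ge0$, supported on $1/2\le|s|\le2$, with $\sum_{k\in\mathbb Z}\phi(2^{-k}s)=1$ for $s\ne0$. Write $\chi(s)=s\phi(s)=\int e^{i\xi s}d\mu(\xi)$, and let $C_0=\max\{2,\|\mu\|\}$. Define
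$$(Z_k)_{ij}=C_0^{-1}\chi(2^{-k}\Delta_{ij})R_{ij}.$$
The Fourier representation expresses $C_0Z_k$ as a $\mu$-integral of matrices obtained by multiplying $R$ on both sides by diagonal unitaries. So each $Z_k$ is a contraction. Only finitely many are nonzero, and
$$K=C_0\sum_k2^kZ_k,\qquad\sum_k|(Z_k)_{ij}|^2\le|R_{ij}|^2.\tag{6}$$

*Step 3: cheap pairs.* Fix $k$. Among the pairs of length at least $2^{k-1}$, repeatedly choose a cheapest one disjoint from those already chosen, until none remains. This gives pairs $e_{k,1},\dots,e_{k,r_k}$ with nondecreasing costs $g_{k,r}$. Put $s_{k,r}=\sigma_{4r-3}(Z_k)$.

Set to zero the rows and columns of $Z_k$ indexed by the first $r-1$ chosen pairs. This is a perturbation of rank at most $4(r-1)$. For $r=r_k+1$ nothing remains, so $s_{k,r}=0$ for $r>r_k$. For $r\le r_k$, every remaining nonzero entry has cost at least $g_{k,r}$. Lemma 1 with $p=2$ therefore gives
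$$\sum_{l\ge r}s_{k,l}^2\le\sum_{i,j:\ \gamma_{ij}\ge g_{k,r}}|(Z_k)_{ij}|^2 .$$
Multiply by $g_{k,r}-g_{k,r-1}$, where $g_{k,0}=0$, and sum over $r$ and $k$. By (5) and (6),
$$\sum_k\sum_{r\le r_k}g_{k,r}s_{k,r}^2\le2\langle Y,H\rangle.\tag{7}$$

*Step 4: the permutations.* Fix $t$. Go through the pairs $e_{k,r}$ with $s_{k,r}>t$ in order of decreasing length, keeping each pair that is disjoint from those already kept. On a kept pair $\{i,j\}$, let $\pi_t$ exchange the two coordinates and multiply them by $\eta$. On a kept singleton it multiplies by $\eta$, and elsewhere it is the identity.

Each kept pair contributes at most its cost to $\langle x,a-\pi_ta\rangle$. Thus
$$\langle x,a-\pi_ta\rangle\le\sum_{k,r:\ s_{k,r}>t}g_{k,r}.$$
Integrating against $t\,dt$ and using (7) proves the second inequality in (4).

Let $w_t$ be the decreasing rearrangement of $|a-\pi_ta|$. If $s_{k,r}>t$, each of the disjoint pairs $e_{k,1},\dots,e_{k,r}$ meets a kept pair of length at least $2^{k-1}$. Hence $w_t(r)\ge2^{k-1}$, and summing a geometric series gives
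$$\sum_k2^ks_{k,r}=\int_0^1\sum_{k:\ s_{k,r}>t}2^k\,dt\le4\int_0^1w_t(r)\,dt.$$
By Ky Fan's inequalities, $\|K\|_m\le C_0\|\sum_k2^k\Sigma(Z_k)\|_v$. Every nonnegative nonincreasing vector $u$ satisfies $\|u\|_v\le4\|(u_{4r-3})_r\|_v$. Together with (5), this proves the first inequality with $C_1=32C_0$. ∎

We now turn to martingales. In the next two lemmas $E$ is UMD, and
$$\beta=\beta(E),\qquad\ell=\lceil12\beta\rceil,\qquad p=\ell+2\le15\beta,\qquad L=2^p.$$
For a nonincreasing $u\ge0$ on $J$, let $u^{[\lambda]}(t)=u(\lambda t)$ for $t\in J$. Here $u$ is zero to the right of $J$, and arguments are rounded up when $J$ is discrete. The triangle inequality gives $\|u^{[1/k]}\|_v\le k\|u\|_v$ for integers $k\ge1$. The following is a quantitative form of the known fact that UMD forces nontrivial Boyd indices.

**Lemma 3 (Dilations).** *For every nonincreasing $u\ge0$ in $E$,*
$$\|u^{[L]}\|_v\le\tfrac14\|u\|_v,\qquad\|u^{[1/L]}\|_v\le\tfrac L4\|u\|_v .$$

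*Proof.* Let $\Lambda=2^\ell=L/4$. Consider a symmetric norm on $\mathbb R^\Lambda$ with UMD constant at most $\beta$ and with basis vectors of norm one. Index the basis by $\{\pm1\}^\ell$, and let $h(\omega)=e_\omega$.

On each of the $2^{\ell-j}$ coordinates that first disagree with $\omega$ in position $j$, we have $|d_jh(\omega)|=2^{j-\ell-1}$. So the coordinates of $\mathsf Sh(\omega)$ sum to at least $\ell/2$. Averaging over permutations and using (3) gives $\frac{\ell}{2\Lambda}\|\mathbf 1\|\le\sqrt2\beta$, whence $\|\mathbf 1\|\le\Lambda/4$. The same bound holds for the dual norm, whose value at $\mathbf 1$ is $\Lambda/\|\mathbf 1\|$. Thus $4\le\|\mathbf 1\|\le\Lambda/4$.

Suppose that $w\ge0$ is nonincreasing and vanishes for $t>|J|/\Lambda$. Then $w^{[1/\Lambda]}$ is equimeasurable with a sum of $\Lambda$ disjoint copies of $w$. Applying the preceding bounds to their span gives
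$$4\|w\|_v\le\|w^{[1/\Lambda]}\|_v\le\tfrac\Lambda4\|w\|_v.\tag{8}$$

For the first claim, take $w=u^{[\Lambda]}$ and note that $u^{[L]}\le w$ and $w^{[1/\Lambda]}\le u$.

For the second, suppose first that $J=\{1,\dots,n\}$ with $n<\Lambda$. Then $\|u^{[1/L]}\|_v\le n\|u\|_v$, which suffices. Otherwise take $w=u1_{\{t\le|J|/\Lambda\}}$. Then $u^{[1/L]}=w^{[1/L]}$ on $J$; in the finite case this uses $\lceil y/4\rceil\le\lfloor y\rfloor$ for $y\ge1$. By (8), its norm is at most $4\|w^{[1/\Lambda]}\|_v\le\Lambda\|u\|_v$. ∎

A single singular value is not a norm, so we replace it by a $K$-functional:
$$N_t(X)=\inf\{t^{-1/p'}\|Y\|_{p'}+t^{-1/p}\|Z\|_p:\ X=Y+Z\}.$$
The upper estimate below follows the pattern of Boyd's interpolation argument [22].

**Lemma 4 (Vectorization by UMD norms).** *Each norm $N_t$ has UMD constant at most $Cp$. For $X\in E(\mathcal M)$,*
$$\sigma_t(X)\le N_t(X),\qquad\|(N_t(X))_{t\in J}\|_v\le(4p+4)\|X\|_m .$$

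*Proof.* The norm $N_t$ is a quotient norm of a weighted $\ell_1$ sum of $L_{p'}(\mathcal M)$ and $L_p(\mathcal M)$. This sum is within a factor $\sqrt2$ of the corresponding $\ell_2$ sum, so (2) proves the first claim.

If $X=Y+Z$, then Hölder's inequality and Lemma 1 give
$$\sigma_t(X)\le\frac1t\int_0^t\big(|\sigma_s(X)-\sigma_s(Z)|+\sigma_s(Z)\big)\,ds\le t^{-1/p'}\|Y\|_{p'}+t^{-1/p}\|Z\|_p .$$

For the upper bound, let $X=W|X|$ be the polar decomposition and let $u=\Sigma(X)$. Take $Z=W\min\{|X|,u(t)\}$ and $Y=X-Z$. For matrices, both pieces lie in the same space $S(U,V)$ as $X$.

Now $\sigma_s(Y)\le u(s)$, and $\sigma_s(Y)=0$ for $s>t$. Also $\sigma_s(Z)=\min\{u(s),u(t)\}$ almost everywhere. Split the integral for $Y$ at the points $2^{-k}t$, and the integral for $Z$ at $Lt,L^2t,\dots$. This gives
$$N_t(X)\le\sum_{k\ge1}2^{-k/p'}u(2^{-k}t)+\sum_{j\ge0}2^{j+1}u(L^jt).$$
Lemma 3 yields $\|u^{[2^{-k}]}\|_v\le2^k4^{-\lfloor k/p\rfloor}\|u\|_v$ and $\|u^{[L^j]}\|_v\le4^{-j}\|u\|_v$. Finally,
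$$\sum_{k\ge1}2^{k/p}4^{-\lfloor k/p\rfloor}\le4p,\qquad\sum_{j\ge0}2^{j+1}4^{-j}=4.\qquad∎$$

The last lemma reduces a Banach-valued martingale transform to scalar square functions. Its first step is Lacey's sparse domination argument [20].

**Lemma 5.** *Let $\mathcal Y$ be UMD, $f:\Omega\to\mathcal Y$ and $g:\Omega\to[0,\infty)$. Put $h=\|f\|_{\mathcal Y}$. Then*
$$\mathbb E\big[\|T_\varepsilon f\|_{\mathcal Y}\,g\big]\le2000\,\beta(\mathcal Y)\,\mathbb E[\mathsf Gh\cdot\mathsf Gg].$$

*Proof.* Write $b=\beta(\mathcal Y)\ge1$. A cube of level $k$ is a subset of $\Omega$ on which the first $k$ coordinates are fixed. Let $h_Q$ be the mean of $h$ on a cube $Q$, and let $|Q|$ be the measure of $Q$.

*Step 1.* Fix $Q$ of level $k$, and put $T_Qf=1_Q\sum_{j>k}\varepsilon_jd_jf$. If $h_Q=0$, then $T_Qf=0$ and no subcubes are needed below. Otherwise, on $Q$, stop at the first $j>k$ for which
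$$\mathbb E_jh>4h_Q\quad\text{or}\quad\Big\|\sum_{k<i\le j}\varepsilon_id_if\Big\|>18b\,h_Q .$$
By Doob's inequality, the first condition is ever met on at most a quarter of $Q$.

Since $\mathbb E_jh\le2\mathbb E_{j-1}h$, the martingale $\mathbb E_jf-\mathbb E_kf$, stopped by the first condition alone, is bounded by $9h_Q$. Its transform has normalized $L_2(Q)$ norm at most $9b\,h_Q$. By Doob's inequality again, that transform ever exceeds $18b\,h_Q$ on at most a quarter of $Q$. So the stopping cubes $Q'$ cover at most half of $Q$.

The increment at the stopping time has norm at most $12h_Q$. Therefore
$$\|T_Qf\|\le30b\,h_Q1_Q+\sum_{Q'}\|T_{Q'}f\|.$$
Iterate this from $Q=\Omega$, and use $\|d_0f\|\le h_\Omega$. We obtain a family $\mathcal F$ of cubes, with pairwise disjoint sets $F_Q=Q\setminus\bigcup Q'$ of measure at least $|Q|/2$, such that
$$\mathbb E\big[\|T_\varepsilon f\|\,g\big]\le31b\sum_{Q\in\mathcal F}h_Q\,g_Q\,|Q|.\tag{9}$$

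*Step 2.* Let $u\ge0$, and let $Q$ be a cube of level $k$ with $u_Q>0$. Define on $Q$
$$z=\sum_{j>k}1\Big\{\sum_{k<i\le j}|d_iu|^2\le u_Q^2/16\Big\}\,d_ju .$$
The indicators are predictable, because $|d_ju|$ depends only on the first $j-1$ coordinates. Hence the mean of $z^2$ on $Q$ is at most $u_Q^2/16$. Wherever $\mathsf Gu<u_Q/4$, we have $z=u-u_Q<-3u_Q/4$. By Chebyshev's inequality this happens on at most $1/9$ of $Q$.

Apply this to $h$ and $g$. Since $1/2-2/9>1/4$, we have $\mathsf Gh\cdot\mathsf Gg\ge h_Qg_Q/16$ on a subset of $F_Q$ of measure at least $|Q|/4$. Thus
$$h_Qg_Q|Q|\le64\,\mathbb E[1_{F_Q}\mathsf Gh\cdot\mathsf Gg].$$
Substituting in (9) finishes the proof. ∎

## IV. Main Result

For discrete $J$, each $S(U,V)$ is an isometric copy of $E$. Hence $\delta_m\le\delta_v$ and $\beta(E(\mathcal M))\ge\beta(E)$. The main theorem gives inequalities in the other direction, with constants independent of the dimension and of the norm.

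**Theorem 1 (Main Theorem).** *Let $E$ be a symmetric space on $J$.*

*(a) If $J$ is discrete, then for $0<\epsilon\le2$,*
$$\delta_m(\epsilon)\ge\frac{c\,\delta_v(c\epsilon)}{\log(4/\epsilon)} .$$

*(b) If $J$ is discrete, $q>2$ and $\delta_v(\epsilon)\ge\kappa\epsilon^q$ for all $\epsilon$, then $\delta_m(\epsilon)\ge c_q\kappa\epsilon^q$ for all $\epsilon$. Here $c_q>0$ depends only on $q$.*

*(c) For every $J$ and $\mathcal M$ as in Section II, if $E$ is UMD then so is $E(\mathcal M)$, and*
$$\beta(E(\mathcal M))\le C\,\beta(E)^4 .$$

*Proof of (a) and (b).* There is nothing to prove unless $\delta_v$ is positive somewhere in $(0,2)$. In that case $E$ is reflexive by James's theorem, so finite matrices are dense in $E(\mathcal M)$. We may therefore take $J=\{1,\dots,n\}$.

Let $\|A\|_m,\|B\|_m\le1$ and $\|A-B\|_m\ge\epsilon$. Write $\|(A+B)/2\|_m=1-\delta$. We need a lower bound on $\delta$, and may assume $\delta\le1/4$.

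Choose bases in which $(A+B)/2$ is diagonal, so that its restriction space $S(U,V)$ consists of the diagonal matrices. The diagonal part $A_d$ of $A$ is the average of $DAD$ over all diagonal sign matrices $D$. Hence $\|A_d\|_m,\|B_d\|_m\le1$. Also $A_d+B_d=A+B$, so both diagonal parts have norm at least $1-2\delta$.

If $\|A_d-B_d\|_m\ge\epsilon/3$, then $\delta\ge\delta_v(\epsilon/3)$ and we are done. Otherwise we may assume $\|A-A_d\|_m\ge\epsilon/3$. Choose $D$ with $\|A-DAD\|_m\ge\epsilon/3$, and put
$$G=\tfrac34A+\tfrac14DAD,\qquad H=G-DGD=\tfrac12(A-DAD).$$
Then $A=G+H/2$ and $\|H\|_m\ge\epsilon/6$. Since $G_d=A_d$, we have $1-2\delta\le\|G\|_m\le1$.

Let $G=U\operatorname{diag}(a)V^*$ be a singular value decomposition. Choose a nonnegative nonincreasing $x$ of dual norm one with $\langle x,a\rangle=\|a\|_v$. By von Neumann's trace inequality, $Y=U\operatorname{diag}(x)V^*$ has dual norm one. Therefore
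$$\langle Y,H\rangle=2\big(\langle Y,A\rangle-\|G\|_m\big)\le4\delta .$$
Since $1/2\le\|a\|_v\le1$, every signed permutation $\pi$ satisfies
$$\langle x,a-\pi a\rangle\ge2\Big(\|a\|_v-\Big\|\frac{a+\pi a}2\Big\|_v\Big)\ge\delta_v(\|a-\pi a\|_v).$$
Apply Lemma 2, and put $\psi(t)=\|a-\pi_ta\|_v\in[0,2]$ and $\epsilon'=\epsilon/(24C_1)$. We obtain
$$\int_0^1\psi\,dt\ge4\epsilon',\qquad\int_0^1t\,\delta_v(\psi(t))\,dt\le4\delta.\tag{10}$$

Under the hypothesis of (b), Hölder's inequality gives
$$4\epsilon'\le\Big(\int_0^1t\psi^q\,dt\Big)^{1/q}\Big(\int_0^1t^{-1/(q-1)}dt\Big)^{1-1/q}\le\Big(\frac{4\delta}\kappa\Big)^{1/q}\Big(\frac{q-1}{q-2}\Big)^{1-1/q}.$$
This proves (b).

For (a), let $I=\{t\in[\epsilon'/2,1):\psi(t)\ge\epsilon'\}$. The complement of $I$ contributes at most $2\epsilon'$ to the first integral in (10). By Cauchy–Schwarz,
$$4\epsilon'^2\le\log(2/\epsilon')\int_It\psi^2\,dt .$$
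By (1), $\delta_v(\epsilon')\psi^2\le C\epsilon'^2\delta_v(\psi)$ on $I$. Hence $\delta_v(\epsilon')\le C\delta\log(2/\epsilon')$, which proves (a).

*Proof of (c).* Since $E$ is reflexive, its dual is the Köthe dual $E'$, and $\beta(E')=\beta(E)=\beta$. Let $f:\Omega\to E(\mathcal M)$, and put $h(\omega,t)=N_t(f(\omega))$. Take $g\ge0$ with $\|g\|_{L_2(E')}\le1$.

For each $t$, apply Lemma 5 to the norm $N_t$ and the function $g(\cdot,t)$. Integrate over $J$, and use Lemma 4 and (3):
$$\begin{aligned}
\mathbb E\int_J\sigma_t(T_\varepsilon f)\,g&\le\int_J\mathbb E\big[N_t(T_\varepsilon f)\,g\big]\le Cp\;\mathbb E\int_J\mathsf Gh\cdot\mathsf Gg\\
&\le9Cp\beta^2\|h\|_{L_2(E)}\le9Cp(4p+4)\beta^2\|f\|_{L_2(E(\mathcal M))}.
\end{aligned}$$
The supremum of the left side over $g$ is $\|T_\varepsilon f\|_{L_2(E(\mathcal M))}$. Since $p\le15\beta$, the claim follows. ∎

### A. Application of the Main Theorem to smoothness

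By Lindenstrauss duality, a norm has modulus of smoothness of power type $r\in(1,2]$ exactly when its dual has modulus of convexity of power type $r'$. For reflexive $E$, the dual of $E(\mathcal M)$ is isometrically $E'(\mathcal M)$. Part (b) therefore gives the following.

**Corollary 1.** *Let $J$ be discrete and $1<r<2$. If $\|\cdot\|_v$ has modulus of smoothness of power type $r$, then so does $\|\cdot\|_m$.*

### B. Application of the Main Theorem to Fourier series

Rubio de Francia [14] asked whether every UMD space is a complex interpolation space between a UMD space and a Hilbert space. He also asked whether Carleson's theorem holds for functions with values in a UMD space. Part (c) gives both conclusions for the spaces $E(\mathcal M)$.

**Corollary 2.** *Let $E$ be a complex symmetric UMD space. Up to an equivalent norm, $E(\mathcal M)=[\mathcal Y,L_2(\mathcal M)]_\theta$ for a UMD space $\mathcal Y$ and some $0<\theta<1$. For $1<r<\infty$, the Fourier series of every $f\in L_r(\mathbb T;E(\mathcal M))$ converges to $f$ almost everywhere in the norm of $E(\mathcal M)$.*

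*Proof.* By [14], a UMD function space has a nontrivial concavification that is UMD after renorming. Renorming by the convex hull of the unit ball preserves symmetry. In terms of Calderón products, this says that $E=F^sL_\infty^{1-s}$, with $F$ symmetric and UMD and $0<s<1$.

Apply the same result to $F'$ and use Lozanovskii duality. This gives $F=F_1^{\lambda}L_1^{1-\lambda}$, with $F_1$ symmetric and UMD and $0<\lambda<1$. Thus
$$E=F_1^{\lambda s}L_1^{(1-\lambda)s}L_\infty^{1-s}.$$
Since $L_2=L_1^{1/2}L_\infty^{1/2}$, for small $\theta>0$ we can write $E=E_0^{1-\theta}L_2^\theta=[E_0,L_2]_\theta$. Here $E_0$ is a Calderón product of $F_1$ and some $L_\rho$ with $1<\rho<\infty$, so it is symmetric and UMD.

Complex interpolation of reflexive symmetric spaces commutes with $E\mapsto E(\mathcal M)$ [17], [25]. By Theorem 1(c), we may take $\mathcal Y=E_0(\mathcal M)$. Hytönen and Lacey [21] proved the stated convergence for every space $[\mathcal Y,\mathcal H]_\theta$ with $\mathcal Y$ UMD and $\mathcal H$ Hilbert. ∎

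## V. The Gap between Vectors and Matrices at Power Type 2

We now show that the logarithm in Theorem 1(a) cannot be replaced by a smaller power, and that (b) fails at $q=2$. The norm is built from a supremum of paraboloids, in the spirit of the convex extension formulas of [24]. In this section constants may depend on $p$.

**Theorem 2.** *Let $1<p<2$. Over either scalar field, there is a symmetric norm equivalent to $\|\cdot\|_p$ on $\ell_p$ such that, for all small $\epsilon$,*
$$\delta_v(\epsilon)\ge c\,\epsilon^2\qquad\text{and}\qquad\delta_m(\epsilon)\le\frac{C\epsilon^2}{(\log(1/\epsilon))^{2/p-1}} .$$

*Proof.* Put $a_i=2^{-i}$, $y_i=2^{-\lceil i/2\rceil}$ and $x=a+y$. Let $\pi$ range over all permutations of $\mathbb N$ combined with unimodular multipliers.

*Step 1: an inequality on the orbit of $a$.* We claim that
$$\|a-\pi a\|_1^2\le200\,\Phi,\qquad\text{where }\Phi=\langle x,a-\pi a\rangle.\tag{11}$$
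Write $(\pi a)_i=\omega_ib_i$, with $|\omega_i|=1$ and $b$ a rearrangement of $a$. Put $z_i=\min\{a_i,b_i\}$. Since $\langle y,a-b\rangle\ge0$,
$$\Phi\ge\tfrac12\|a-b\|_2^2+\tfrac12\sum_iy_iz_i|1-\omega_i|^2 .$$
If $k$ is the first index at which $a$ and $b$ differ, then $\|a-b\|_2\ge2^{-k-1}$ and $\|a-b\|_1\le2^{2-k}$. Thus $\|a-b\|_1\le8\sqrt{2\Phi}$. Since $\sum_ia_i/y_i=3$, Cauchy–Schwarz gives $\sum_iz_i|1-\omega_i|\le\sqrt{6\Phi}$. The sum of these two quantities bounds $\|a-\pi a\|_1$, which proves (11).

*Step 2: the norm.* With $\kappa=1/800$, define on $\ell_p$
$$f(u)=\sup_\pi\big\{\langle x,\pi u\rangle+\kappa\|\pi u-a\|_p^2\big\}.$$
This function is convex, coercive, invariant under every $\pi$, and Lipschitz on bounded sets. By (11), $f(a)=\langle x,a\rangle=16/21$, while $f(0)\le\kappa$. So $\{f\le f(a)\}$ is the unit ball of a symmetric norm $\|\cdot\|_v$ equivalent to $\|\cdot\|_p$. Its unit sphere is $\{f=f(a)\}$.

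The inequality
$$\Big\|\frac{u+w}2\Big\|_p^2+(p-1)\Big\|\frac{u-w}2\Big\|_p^2\le\frac{\|u\|_p^2+\|w\|_p^2}2$$
from [3] shows that, for $u,w$ in the unit ball,
$$f\Big(\frac{u+w}2\Big)\le f(a)-\frac{\kappa(p-1)}4\|u-w\|_p^2 .$$
On the unit ball, the Lipschitz property gives $f(a)-f(z)\le C(1-\|z\|_v)$. Hence $\delta_v(\epsilon)\ge c\epsilon^2$.

*Step 3: an upper bound for $f$.* Suppose that $u-a/2$ is nonnegative and nonincreasing. The rearrangement inequality gives $\langle x,\pi u\rangle\le\langle x,u\rangle-\Phi/2$. By (11), $\kappa\|\pi u-a\|_p^2\le2\kappa\|u-a\|_p^2+\Phi/2$. Therefore
$$f(u)\le\langle x,u\rangle+2\kappa\|u-a\|_p^2.\tag{12}$$

*Step 4: the matrices.* Let $k\ge1$ and $0<h\le4^{-k-1}$. Put $A=\operatorname{diag}(a)$. Let $H$ have entry $h$ in positions $(2r-1,2r)$ and $(2r,2r-1)$ for $r\le k$, and zeros elsewhere.

The matrices $A+H$ and $A-H$ have the same singular value vector $u$. Diagonalizing the $2\times2$ blocks gives
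$$u_{2r-1}=a_{2r-1}+e_r,\qquad u_{2r}=a_{2r}-e_r,\qquad0\le e_r\le4^rh^2\le4^{-r}/16$$
for $r\le k$, and $u_i=a_i$ for $i>2k$. So $u-a/2$ is nonnegative and nonincreasing, and $\|u-a\|_1\le h$. Moreover,
$$\langle x,u-a\rangle=\sum_{r\le k}4^{-r}e_r\le kh^2 .$$
By (12), $f(u)\le f(a)+2kh^2$.

Put $\lambda=\|A\pm H\|_m$, so that $\lambda\ge\|A\|_m=1$. Convexity of $f$ on the segment from $0$ to $u$ gives
$$\lambda-1\le\frac{f(u)-f(a)}{f(a)-f(0)}\le4kh^2\le1 .$$
The unit vectors $(A\pm H)/\lambda$ are at distance at least $\|H\|_m\ge c\,k^{1/p}h$. Their midpoint has norm at least $1-4kh^2$.

Given a small $\epsilon$, take $k=\lfloor\frac12\log_4(1/\epsilon)\rfloor$ and $h=\epsilon/(c\,k^{1/p})$. Then $h\le4^{-k-1}$, and $\delta_m(\epsilon)\le C\epsilon^2k^{1-2/p}$. ∎

The exponent $2/p-1$ tends to $1$ as $p\to1$, so the exponent of the logarithm in Theorem 1(a) is optimal. By duality, Corollary 1 fails at $r=2$.

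The example also limits what can be transferred for regularizers. The function $f$ is strongly convex with respect to $\|\cdot\|_p$. Along $\pm H$, the function $f\circ\Sigma$ increases by at most $2kh^2$, whereas $\|H\|_p^2=(2k)^{2/p}h^2$. So $f\circ\Sigma$ is not strongly convex with respect to the Schatten $p$-norm.

## VI. Conclusions

For an arbitrary symmetric norm, convexity of power type $q>2$ and smoothness of power type $r<2$ extend to matrices without renorming. At exponent $2$ there is a real gap between vectors and matrices. For convexity the loss is at most $\log(4/\epsilon)$, and no smaller power of the logarithm suffices.

The UMD property extends to every semifinite von Neumann algebra, with a polynomial bound on the constant. We do not know whether the exponent $4$ in that bound can be reduced to $1$. The convexity estimates are proved here only for matrices and ideals of compact operators.
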